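\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[The Nash-Kuiper theorem in Sobolev spaces]{Isometric immersions in codimension $k$\\ are flexible up to $W^{2,k+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nash-Kuiper theorem for a compact Riemannian manifold of dimension $d$, in codimension $k<d$, holds in $W^{1+s,p}$ whenever $s<1$ and $sp<k+1$. It fails in $W^{2,k+1}$, for every metric. This determines the threshold between flexibility and rigidity in the Sobolev scale based on $L^{k+1}$, for all $1\le k<d$. The construction replaces a subsolution by a piecewise affine solution of bounded local complexity, and rounds off its faces in the order of increasing codimension.
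\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $d$, with or without boundary. We study the isometric immersion system in codimension $k$:
\begin{equation}\label{II}
\D(u)=0,\qquad\mbox{where }\ \D(u)=g-(\nabla u)^T\nabla u\quad\mbox{for }\ u:M\to\R^{d+k}.
\end{equation}
By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, for $k\ge1$ every strictly short immersion, that is one with $\D(u)>0$, is a uniform limit of $\C^1$ solutions to (\ref{II}). The same holds for embeddings. For $k<d$ this flexibility is lost in the class $\C^2$ \cite{Tompkins,CK}. Finding the regularity at which it is lost is a long-standing problem, see \cite[section 3.5]{Gromov}. We solve it in the scale of spaces $W^{1+s,k+1}$. Our main result is:

\begin{theorem}\label{th_final}
Let $1\le k<d$, and let $s\in(0,1)$, $p\in[1,\infty)$ satisfy:
\begin{equation}\label{range}
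sp<k+1.
\end{equation}
There is $\beta>0$ such that every $\C^1$ isometric immersion $u:M\to\R^{d+k}$ is a $\C^1$ limit of isometric immersions of class $\C^{1,\beta}\cap W^{1+s,p}$. Consequently, every strictly short immersion (embedding) is a uniform limit of isometric immersions (embeddings) of this class.
\end{theorem}

For $p=k+1$ the range (\ref{range}) contains all $s<1$. At $s=1$, the classical obstruction persists:

\begin{theorem}\label{th_rigid}
Let $1\le k<d$. There is $\delta>0$, depending only on $(M,g)$, such that no $u\in W^{2,k+1}(M,\R^{d+k})$ solving (\ref{II}) almost everywhere takes values in a ball of radius $\delta$.
\end{theorem}

Since small multiples of an immersion are strictly short, we obtain:

\begin{corollary}
Let $1\le k<d$, $s>0$, and assume that $M$ immerses in $\R^{d+k}$. Every strictly short immersion is a uniform limit of $W^{1+s,k+1}$ solutions to (\ref{II}) if and only if $s<1$.
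\end{corollary}

\subsection{Earlier results on flexibility.}
These concern the spaces $\C^{1,\alpha}$. Write $d_*=d(d+1)/2$. In codimension one, flexibility for $\alpha<1/(1+2d_*)$ was announced by Borisov and proved in \cite{CDS}. The range was enlarged to $\alpha<1/(1+d^2-d)$ in \cite{CHI} and to $\alpha<1/(2d-1)$ in \cite{Inauen}. In codimension $k$, the exponent $1/(1+2d_*/k)$ was reached in \cite{LL}, following the analogous result \cite{Lew} for the Monge-Amp\`ere system. All exponents $\alpha<1$ are available when $k\ge d_*-d+1$, see \cite{CHIL,IL}. For $k<d$ none of these exponents exceeds $1/3$, so they give Theorem \ref{th_final} at best for $s<1/3$.

\subsection{Earlier results on rigidity.}
Isometric immersions of flat domains are developable when they belong to $W^{2,p}$ with $p\ge\min\{2k,d\}$, see \cite{Pakzad,JP}. For $d=2$, $k=1$ the same holds in $\C^{1,\alpha}$ with $\alpha>2/3$ \cite{DP}, and in $W^{1+s,2/s}$ with $s\ge2/3$ \cite{LPS}. By the last result, the line $sp=k+1$ is optimal when $d=2$, $k=1$ and $2<p\le3$. We make no claim of optimality in the other cases with $p>k+1$. The exponent $\beta$ in Theorem \ref{th_final} is small, and we do not improve the known H\"older exponents.

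\subsection{The method of this paper.}
We let the amplitude and the length scale of a subsolution vary from point to point. Let $U$ be an open subset of a closed manifold or of $\R^d$. A \emph{regular subsolution} is a triple $(u,a,r)$, where $u:U\to\R^{d+k}$ and $a:U\to(0,1]$ are smooth and $r:U\to(0,1]$ is $1$-Lipschitz. We require that each ball $B(x,r(x))$ lies in $U$, and that in its normal coordinates:
\begin{equation}\label{regular}
\begin{aligned}
&|\nabla^i(\D(u)-a^2g)|\le\eta\, a(x)^2r(x)^{-i}&&\mbox{for }0\le i\le4,\\
&|\nabla^ia|+|\nabla^{i+1}u|\le \eta\, a(x)r(x)^{-i}&&\mbox{for }1\le i\le4.
\end{aligned}
\end{equation}
Here $\eta>0$ is a small dimensional constant. Theorem \ref{th_final} follows by iterating the next ``stage''.

\begin{theorem}\label{th_stage}
Let $1\le k<d$ and let $s,p$ be as in Theorem \ref{th_final}. There exist $\tau,c,C>0$ with the following property. Let $(u,a,r)$ be a regular subsolution with $a\le\tau$, $r\le\tau a$ and $\int_Ua^pr^{-sp}<\infty$. Then there is a regular subsolution $(\tilde u,\tilde a,\tilde r)$ such that:
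\begin{align}
&\tilde a\le a/2,\qquad cr\le\tilde r\le\tau\tilde a,\qquad|\tilde u-u|+|\nabla\tilde u-\nabla u|\le Ca,\label{st1}\\
&\int_U\tilde a^p\tilde r^{-sp}\le\frac12\int_Ua^pr^{-sp}+C\int_Ua^{p-sp}.\label{st2}
\end{align}
\end{theorem}

At small amplitudes, (\ref{II}) is modelled by the von K\'arm\'an system. In that model we replace $u$ by a piecewise affine exact solution with boundedly many faces in each ball of radius $r$. Rounding off a face of codimension $j$ is a $j$-dimensional problem. For $j\le k$ we solve it in $\C^{1,\alpha}$ with $\alpha$ arbitrarily close to $1$, by corrugations whose directions in $\R^k$ are chosen so that they do not interact. For $k<j<d$ we solve it by induction on the dimension. The defect then survives essentially only within distance $\epsilon r$ of the vertices, and the integral in (\ref{st2}) gains the factor $\epsilon^{d-sp}$. The first dimension in which this gain is needed is $k+1$, which explains (\ref{range}).

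Several ideas come from elsewhere. Piecewise affine isometries are built with the cone construction of Brehm \cite{Brehm}. Approximating short maps by origami and smoothing the folds is the strategy of Conti and Maggi \cite{CM} for thin sheets. That large constants on the finished part of a self-similar construction are harmless is used by Wenger and Young \cite{WY}; see also \cite{RZZ} for fractional regularity in convex integration. Oscillatory errors are moved into a symmetric gradient by integration by parts, as in \cite{CHI}. The general position count in section \ref{sec_low} resembles that in the coverings of Kolmogorov and Ostrand \cite{Ostrand}, and we localize by random partitions as in \cite{LN}.

\subsection{Organization of the paper.}
Section \ref{sec_prep} introduces the model and states the completion result, Proposition \ref{completion}. Section \ref{sec_low} proves it in dimensions $j\le k$. Section \ref{sec_PL} constructs the piecewise affine solutions. Section \ref{sec_stage} deduces Theorem \ref{th_stage} in dimension $d$ from Proposition \ref{completion} in dimensions $j<d$. Section \ref{sec_NK} deduces Proposition \ref{completion} in dimension $d$, which closes the induction, and proves Theorem \ref{th_final}. Theorem \ref{th_rigid} is proved in section \ref{sec_rigid}.

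\subsection{Notation.}
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for two-sided bounds, also between quadratic forms. We put $\langle x\rangle=1+|x|$, and $\phi_r$ is a standard radial mollifier supported in $B(0,r)$. ``PL'' means continuous and affine on the simplices of a locally finite triangulation.

Closed manifolds are regarded as isometrically embedded in a Euclidean space \cite{Nash2}, so that $\nabla u$ is a matrix field and its oscillation is defined. Dilating the manifold and $u$ by the same factor does not change $\nabla u$. We may and do assume that the reach is at least $10$, and that in normal coordinates $y$ on unit balls $|g-\Id|\le|y|^2$, with the finitely many derivatives of $g$ that we use bounded by $1$. Our constants are then independent of the manifold.

\section{Preparatory statements}\label{sec_prep}

On the space of $z=(x,v,w)\in\R^d\times\R^k\times\R^d$ consider the quadratic form
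$$q(z)=|v|^2+2x\cdot w,$$
and its bilinear form $q(z,z')$. For a Lipschitz map $Z=(\varphi,v,w)$ from a subset of $\R^d$ to this space, put $\D(Z)=-[q(\partial_iZ,\partial_jZ)]_{ij}$. We call $Z$ \emph{null} if $\D(Z)=0$, and a \emph{graph} if $\varphi=id$. For graphs we recover the von K\'arm\'an defect:
$$\D(Z)=-(\nabla v)^T\nabla v-2\sym\nabla w.$$
A linear change of variables of Minty's type \cite{Minty} links it exactly to (\ref{II}):
\begin{equation}\label{minty}
y=x-\tfrac12w,\qquad u=(x+\tfrac12w,\,v),\qquad q(z)=|u|^2-|y|^2.
\end{equation}
Thus null subspaces have dimension at most $d$. In particular:
\begin{equation}\label{maximal}
\mbox{a null vector $q$-orthogonal to a null $d$-dimensional subspace lies in it.}
\end{equation}
By \emph{symmetries} we mean the affine maps generated by translations and by:
$$(Ox,v,Ow),\qquad(\ell x,\,a\ell v,\,a^2\ell w),\qquad(x,\ v+Bx,\ w-B^Tv-\tfrac12B^TBx+\Omega x),$$
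where $O$ is orthogonal, $a,\ell>0$, $B\in\R^{k\times d}$ and $\Omega$ is skew. They multiply $q$ by positive constants. We let them act on maps $Z$, changing the independent variable in the same way as $x$. The second one multiplies $\D$ by $a^2$, and the third one preserves $\D$.

If $Z_0,Z_1$ have the same first component and $Z=(1-t)Z_0+tZ_1$, with a function $t$ valued in $[0,1]$, then for $h=|\nabla t||Z_1-Z_0|$:
\begin{equation}\label{convex}
\begin{split}
\D(Z)={}&(1-t)\D(Z_0)+t\D(Z_1)+t(1-t)(\nabla v_1-\nabla v_0)^T(\nabla v_1-\nabla v_0)\\
&+O\big(h(|\nabla Z_0|+|\nabla Z_1|+h)\big).
\end{split}
\end{equation}

\begin{lemma}\label{lem_prod}
Let $\gamma\in(0,1)$, $\rho,r>0$. Let $\psi_1,\psi_2$ be smooth, with $|\nabla^i\psi_1|+|\nabla^i\psi_2|\le\rho^{1/2}r^{2-i}$ on $\supp\psi_1$ for $i=1,2$. Then $\sym(\nabla\psi_1\otimes\nabla\psi_2)=E+\sym\nabla w$, with $E,w$ smooth, supported within distance $r$ of $\supp\psi_1$, and:
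$$|E|\lesssim\rho r^2,\qquad[\nabla E]_\gamma\lesssim\rho r^{1-\gamma},\qquad|w|\lesssim\rho r^3.$$
\end{lemma}
\begin{proof}
Call the tensor $F$. Then $\Delta F=\sym\nabla X+R$, where $X=\Delta\psi_1\nabla\psi_2+\Delta\psi_2\nabla\psi_1$ and $R$ is bilinear in the two Hessians. Let $G$ be the radial solution to $\Delta G=\delta_0-\phi_r$ supported in $B(0,r)$. Take $E=F*\phi_r+R*G$ and $w=X*G$. The bounds follow from $|R|\lesssim\rho$, $|X|\lesssim\rho r$ and the $\C^{1,\gamma}$ estimate for Newtonian potentials of bounded functions.
\end{proof}

The next lemma gives a corrugation profile concentrated near grids of several scales.

\begin{lemma}\label{lem_profile}
Fix $\theta\in(0,1/10)$ and integers $N>T\ge1$. Let $K$ be a large integer, $r_i=K^{-i}$, and let $G_i$ be any translate of $r_i\Z$, for $0\le i\le N$. There are smooth $f,F:\R\to\R$ with:
$$(f')^2=1+F'',\qquad|F^{(i)}|\le C,\qquad|f^{(i)}|\le Cr_T^{1-i}\qquad(i=0,1,2),$$
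and $C$ independent of $K$ and of the grids. Moreover $\dist(\cdot,G_i)<\theta r_i$ holds on $\supp f$ for $i\le T$, and on $\supp f''$ for all $i\le N$.
\end{lemma}
\begin{proof}
Let $S_ih$ be the piecewise affine interpolant of $h$ on $G_i$, mollified at scale $\theta r_i/2$. Then $|(S_ih-h)^{(j)}|\lesssim r_i^{2-j}\sup|h''|$ for $j\le2$, and $S_i$ preserves convexity. The function $(S_ih)''$ is supported within $\theta r_i/2$ of $G_i$ and within $2r_i$ of $\supp h''$. Put $H=S_{T-1}\cdots S_0(t^2/2)$.

Translating, assume $0\in G_T$. Apply $S_N\cdots S_{T+1}$ to $r_T\chi(t/r_T)$, where $\chi$ is a fixed bump supported in $[-\theta/2,\theta/2]$. Multiply the result by a constant of order one, to get $f_0$ with $\int(f_0')^2=r_T$. Let $\bar t$ be the barycenter of $(f_0')^2$. The piecewise affine interpolant $\bar H$ of $H$ on $G_T+\bar t$ has $\bar H''=r_T\sum_{z\in G_T}c_z\delta_{z+\bar t}$. Here $0\le c_z\lesssim1$, and $c_z=0$ unless $z$ is within $2r_T$ of $\supp H''$. Set $f=\sum_zc_z^{1/2}f_0(\cdot-z)$. The summands have disjoint supports. Hence $(f')^2=(\bar H*\kappa)''$, for the probability density $\kappa=f_0'(\cdot+\bar t)^2/r_T$ with mean zero. Take $F=\bar H*\kappa-t^2/2$. Both $F$ and $F''$ are bounded, hence so is $F'$.
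\end{proof}

Let now $u\in\C^1(U,\R^{d+k})$ and $\Lambda\ge1$. A ball in $U$ of radius at most $1$ is \emph{$\Lambda$-good} if there is a number $b>0$ such that, on that ball:
$$b^2g\le\D(u)\le\Lambda^2b^2g,\qquad\osc\nabla u\le\Lambda b.$$
Let $r_\Lambda(x)$ be the supremum of radii of $\Lambda$-good balls centered at $x$. It is $1$-Lipschitz, as sub-balls of good balls are good. We need a classical Nash-Kuiper stage with variable parameters.

\begin{lemma}\label{lem_NK}
Let $d,k\ge1$. Given $\Lambda\ge1$ and $\kappa\in(0,1)$ there are $\tau_0,c,C>0$ with the following property. Assume that $r_\Lambda>0$ and $b:=|\D(u)|^{1/2}\le\tau_0$ on $U$, and let $\tau\le\tau_0$. Then there is a regular subsolution $(\tilde u,a,r)$ with:
$$cb\le a\le\kappa b,\qquad c\min\{r_\Lambda,\tau b\}\le r\le\tau a,\qquad|\tilde u-u|+|\nabla\tilde u-\nabla u|\le Cb.$$
\end{lemma}
\begin{proof}
{\bf 1. (Mollification)} The function $\varrho=\min\{r_\Lambda,\tau b\}$ is comparable to the $1$-Lipschitz function $r_0(x)=\frac12\inf_y(\varrho(y)+\dist(x,y))$. Cover $U$ by balls $B_i=B(x_i,r_i)$ with $r_i=r_0(x_i)/10$, forming boundedly many disjoint families. Take $\chi_i\in\C_c^\infty(B_i)$ with $\sum\chi_i^2=1$ and $|\nabla^j\chi_i|\lesssim r_i^{-j}$.

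In normal coordinates on $5B_i$, after a rigid motion, $u=(y+w,v)$ with $|\nabla v|+|\nabla w|\lesssim b$. Hence $|\sym\nabla w|\lesssim b^2$. By the inequalities of Korn and Morrey, on any ball of radius $\ell r_i$ the field $w$ is within $Cb^2\ell r_i$ of an affine map. Let $u_i$ be the mollification of $u$ at scale $\ell r_i$ in these coordinates, and put $u_0=\sum\chi_i^2u_i$. Neighbouring charts differ by rigid motions, up to errors with $j$-th derivatives $O(r_i^{3-j})$. So the $v$-components of $u_i-u$ are $O(\ell br_0)$, and the $w$-components are $O(\ell b^2r_0)$. In:
$$\nabla u_0=\sum\chi_i^2\nabla u_i+\sum(u_i-u)\otimes\nabla\chi_i^2,$$
the first sum is an average of values of $\nabla u$, up to $O(r_0^2)$. By convexity, for small $\ell$ and $\tau_0$ we get $\D(u_0)\approx b^2g$. The above bounds on $v,w$ also give, for $j\ge1$:
\begin{equation}\label{moll}
|\nabla^{j+1}u_0|\lesssim br_0^{-j},\qquad|\nabla^j\D(u_0)|\lesssim b^2r_0^{-j}.
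\end{equation}

{\bf 2. (Corrugations)} Let $a=c\sum\chi_i^2b(x_i)$, with $c$ so small that $a\le\kappa b$ and $\D(u_0)\ge2a^2g$. On a compact set of positive definite matrices one can write $H=\sum_\xi\gamma_\xi(H)^2\xi\otimes\xi$, with finitely many unit vectors $\xi$ and smooth $\gamma_\xi$, see \cite{Nash,CDS}. Thus in the chart of $B_i$ the tensor $\chi_i^2(\D(u_0)-a^2g)$ is a sum of boundedly many terms $A^2\xi\otimes\xi$, with $|\nabla^jA|\lesssim br_0^{-j}$. Given the current map $u'$, we remove one such term by adding:
$$\frac{\sqrt2A}{\lambda}\sin(\lambda\,\xi\cdot y)\,\nu-\frac{A^2}{4\lambda}\sin(2\lambda\,\xi\cdot y)\,\nabla u'\big((\nabla u')^T\nabla u'\big)^{-1}\xi.$$
Here $\nu$ is the normalized projection, onto the normal space of $u'$, of a fixed vector normal at $x_i$. The gradient changes by $O(b)$, and the induced metric by $A^2\xi\otimes\xi+O(b^2/(\lambda r_i))+O(b^4)$. Since $(\nabla u')^T\nu=0$, bounds (\ref{moll}) persist with constants depending on $\lambda r_i$.

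Treat the balls of each disjoint family simultaneously. There are boundedly many rounds. Choose the constants $\lambda r_i$ successively large, and then $\tau_0$ small, so that the final map has $|\D(\tilde u)-a^2g|\le\eta a^2/2$. Then (\ref{regular}) holds with $r$ a small multiple of $r_0$.
\end{proof}

We finally state the result that rounds off the faces. A bounded continuous $f$ on $\R^j$ belongs to $G^{s,p}$ if the function
$$G_f(x)=\sup_{\varrho\le1}\varrho^{-s}\osc_{B(x,\varrho)}f$$
has uniformly bounded $L^p$ norms on unit balls. This class is stable under smooth operations and bi-Lipschitz changes of variable, and $G^{s,\infty}=\C^{0,s}$. A \emph{sheet} is a $\C^1$ map $Z=(\varphi,v,w):\R^j\to\R^{2j+k}$ such that $\nabla Z$ and $\varphi-id$ are bounded and $\sup|\nabla\varphi-\Id|<1/4$. Fix $p\in[1,\infty)$ and put:
$$(p_j,\bar s_j)=(\infty,1)\ \mbox{ for }j\le k,\qquad(p_j,\bar s_j)=\big(p,\min\{1,\tfrac{k+1}p\}\big)\ \mbox{ for }j>k.$$

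\begin{proposition}\label{completion}
For every $j\ge1$ and $s\in(0,\bar s_j)$ there are $s'\in(s,\bar s_j)$ and $\mu_0$ with the following property. Let $Z$ be a sheet on $\R^j$ with $\nabla Z\in G^{s',p_j}$ and $\D(Z)\approx\langle x\rangle^{-\mu}\Id$, where $\mu\ge\mu_0$. Then there is a null sheet $Z'$ with:
$$\nabla Z'\in G^{s,p_j},\qquad|Z'-Z|+|\nabla Z'-\nabla Z|\lesssim\langle x\rangle^{-\mu/6}.$$
\end{proposition}

\section{Delayed corrugations and a proof of Proposition \ref{completion} for $j\le k$}\label{sec_low}

In this section we write $d$ for $j$, so $d\le k$. At step $l$, one rank-one part of the defect is concentrated near a family of hyperplanes and assigned a direction field in $\R^k$. It is cancelled by a corrugation only $T$ steps later. The delay makes the errors caused by the variation of the direction field negligible.

\begin{proof}
{\bf 1. (Reduction to a smooth graph)} We may assume $s\ge1/2$. Put $\varepsilon=1-s$ and take $s'\in(1-\varepsilon/4,1)$. Apply the symmetry $(x,\lambda v,\lambda^2w)$ with small $\lambda$. Through (\ref{minty}), $Z$ defines a map $u(y)$ on $\R^d$ with $\nabla u=(\Id,0)+O(\lambda)$. For some $\Lambda$ independent of $\lambda$, it has $r_\Lambda\gtrsim\langle y\rangle^{-\mu/(2s')}$.

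Apply Lemma \ref{lem_NK} and return through (\ref{minty}). We get a smooth graph $Z_0=(id,v_0,w_0)$ and a smooth $a\approx\langle x\rangle^{-\mu/2}$ such that, with $r=a^{1/s'}$ and $1\le i\le4$:
\begin{equation}\label{Z0}
|\D(Z_0)-a^2\Id|\le2\eta a^2,\quad|\nabla^i\D(Z_0)|\lesssim\frac{a^2}{r^{i}},\quad|\nabla^ia|\lesssim\frac a{r^i},\quad|\nabla^2v_0|\lesssim\frac ar.
\end{equation}
The graph $Z_0$ differs from the graph $\bar Z=Z\circ\varphi^{-1}$ by $O(a)$, and their gradients differ by $O(a^{s'})$. Using (\ref{Z0}) at distances below $r$ and $\bar Z$ at larger ones, we get $\nabla v_0\in\C^{0,s}$, because $(s')^2>s$. Applying the same symmetry again, we can make $\sup a$ as small as we wish without increasing the constants in (\ref{Z0}).

\smallskip
{\bf 2. (Parameters)} Choose $\xi_1,\dots,\xi_{d_*}\in\Z^d$ so that the $\xi_i\otimes\xi_i$ form a basis of symmetric matrices in which $\Id$ has positive coordinates. To find them, take the vectors $e_i+e_j$ with $i\le j$, map them linearly so that their tensor squares add up to $\Id$, and approximate by rational vectors. Extend $\xi_l$ periodically in $l$, and write $[A]_l$ for the coordinate of $A$ along $\xi_l\otimes\xi_l$. For small $\eta$ we have $[\D(Z_0)]_l\approx a^2$.

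Fix integers $T,N$ with $\varepsilon T\ge4d_*+2$ and $\varepsilon N\ge2T+4d_*+2$. For a large integer $K$, let:
$$r_l=K^{-l},\quad\rho_l=K^{\varepsilon l},\quad\delta_l=K^{2d_*+2}\rho_lr_l^2,\quad\gamma=1-\frac\varepsilon2,\quad\Gamma=K^{2d_*+1}.$$
Then:
\begin{equation}\label{TN}
\Gamma\rho_n^{1/2}\le\rho_{n+T}^{1/2},\qquad\Gamma K^T\rho_n^{1/2}\le\rho_{n+N}^{1/2}.
\end{equation}
Until step 8, implicit constants are independent of $K$ and $l$, unless marked as $C_K$. After $K$ we choose a large initial index $l_0$, and arrange $\sup a^2\le\delta_{l_0}$. All indices below are at least $l_0$.

Let $\chi$ be a smooth cutoff, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put:
$$\zeta_l=\delta_l^{1/2}\chi\Big(\frac{a^2}{\delta_l}\Big)\Big(\sum_{n\equiv l \bmod d_*}\delta_n\chi\Big(\frac{a^2}{\delta_n}\Big)^2\Big)^{-1/2},\qquad\mu_l=\zeta_l^2[\D(Z_0)]_l.$$
The sum in parentheses lies between $K^{-2d_*}a^2$ and $4a^2$. Therefore $\D(Z_0)=\sum\mu_l\,\xi_l\otimes\xi_l$, and:
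\begin{equation}\label{mu}
\supp\mu_l\subset\{a^2\ge\delta_l/2\},\qquad\mu_l\lesssim\Gamma^2\rho_lr_l^2,\qquad\mu_l\gtrsim\delta_l\ \mbox{ on }\{a^2\ge\delta_l\}.
\end{equation}
On $\{a^2\ge\delta_l/8\}$ we have $a\ge r_l^{1-\varepsilon/2}$, so $r/r_l\to\infty$ there as $l\to\infty$. For large $l_0$, on that set $a$ is nearly constant on balls of radius $Cr_l$, and:
\begin{equation}\label{slow}
|\nabla^2v_0|\le\rho_l^{1/2},\qquad|\nabla^i\mu_l|\le\rho_lr_l^{2-i},\qquad a|\nabla^i\zeta_l|\le\delta_l^{1/2}r_l^{-i}\qquad(1\le i\le4).
\end{equation}

\smallskip
{\bf 3. (General position)} At step $l$, call an index $n$ \emph{waiting} if $l-T<n<l$, and \emph{recent} if $l-N\le n\le l-T$. Let $\{C_\nu\}$ be the closed cells dual to the vertices of a $\Z^d$-periodic triangulation of $\R^d$. Points lying in $i+1$ of them form a polyhedron of dimension at most $d-i$. For vectors $y_i,y_i'$ define:
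$$H_n^l=\{x:\ \xi_n\cdot(x/r_l-y_{l-n})\in\Z\},\qquad C_{n,\nu}^l=r_l(C_\nu+y'_{l-n}).$$
The \emph{obstacles} at step $l$ are the sets $H_n^l$ with $n$ recent, and the sets $H_n^l\cap C^l_{n,\nu}$ with $n$ waiting. Choose the finitely many $y_i,y_i'$ in general position. Then the points of $H_l^l$ lying in $i$ obstacles form a polyhedron of dimension at most $d-1-i$. Triangulate $H_l^l$ periodically, so that the obstacles meet it in subcomplexes. Then:
\begin{equation}\label{count}
\mbox{a simplex $\sigma$ lies in at most $d-1-\dim\sigma$ obstacles.}
\end{equation}
In the barycentric subdivision, let $K_\sigma$ be the set where the coordinate of the barycenter $x_\sigma$ is the largest. These compact sets cover $H_l^l$ and are star-shaped about $x_\sigma$. The set $K_\sigma$ meets an obstacle only if $\sigma$ lies in it. It meets $K_{\sigma'}$ only if one of $\sigma,\sigma'$ is a face of the other.

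After dilation by $1/r_l$ there are only $d_*$ such configurations, all independent of $K$. So we may fix a small $\theta$, independent of $K$, for which the last two statements still hold with ``meets'' replaced by ``comes within $20\theta r_l$ of''. Lemma \ref{lem_profile}, rescaled by $r_n$, gives functions $f_n,F_n$ of the variable $\xi_n\cdot x$ with:
\begin{equation}\label{fn}
(f_n')^2=1+F_n'',\qquad|F_n^{(i)}|\lesssim r_n^{2-i},\qquad|f_n^{(i)}|\lesssim r_{n+T}^{1-i}\qquad(i\le2).
\end{equation}
Here $f_n$ is supported within $\theta r_l$ of $H_n^l$ for $n\le l\le n+T$. The same holds for $f_n''$ when $n\le l\le n+N$.

\smallskip
{\bf 4. (The inductive setting)} Step $n$ will produce a weight $h_n\ge0$, a correction $c_n$ of $v$, and a field $e_n^n:\R^d\to\R^k$. The field satisfies $|\nabla^ie_n^n|\lesssim r_n^{-i}$, and $|e_n^n|\gtrsim1$ on $\supp f_n$. At each step $l$ at which $n$ is waiting, we set:
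\begin{equation}\label{stair}
e_n^l=\sum_\nu\chi_\nu\,e_n^{l-1}(x_\nu).
\end{equation}
Here $x_\nu\in C_{n,\nu}^l$, and $\{\chi_\nu\}$ is a partition of unity at scale $r_l$, supported within $\theta r_l$ of these cells. Put $e_n=e_n^{n+T-1}$. Then $|\nabla^ie_n|\lesssim r_n^{-1}r_{n+T}^{1-i}$ for $i\ge1$, and $|e_n-e_n^n|\lesssim1/K$. Also, for $n\le l<n+T$:
\begin{equation}\label{span}
e_n(x)\mbox{ is a convex combination of values of $e_n^l$ in }B(x,\theta r_l).
\end{equation}
The corrugation to be added at step $n+T$ is:
$$\hat v_n=f_nA_n,\qquad A_n=h_n^{1/2}e_n/|e_n|.$$
Before step $l$ we have a smooth graph $(id,v,w)$ with $v=v_0+\sum_{n<l}c_n+\sum_{n<l-T}\hat v_n$, whose defect equals:
\begin{equation}\label{ind1}
\sum_{n\ge l}\mu_n\,\xi_n\otimes\xi_n+\sum_{l-T\le n<l}h_n(f_n')^2\,\xi_n\otimes\xi_n+E.
\end{equation}
We assume that:
\begin{equation}\label{ind2}
\begin{split}
&\supp E\subset\{a^2\ge\delta_{l-1}/4\},\qquad|E|\le\delta_l/K,\\
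&[\nabla E]_\gamma\le\rho_lr_l^{1-\gamma},\qquad\sum_{n<l}|\nabla^2c_n|\le\rho_l^{1/2}.
\end{split}
\end{equation}
Initially $E=0$. Call a tensor \emph{admissible} at step $l$ if it equals $E'+\sym\nabla w'$, with $E',w'$ supported in $\{a^2\ge\delta_l/4\}$ and:
$$|E'|\lesssim\rho_lr_l^2,\qquad[\nabla E']_\gamma\lesssim\rho_lr_l^{1-\gamma},\qquad|w'|\le C_K\delta_l^{1/2}(1+\sup|\nabla v|).$$
Whenever such a tensor appears in the defect, we remove $\sym\nabla w'$ by changing $w$, and add $E'$ to $E$. Step $l$ consists of (\ref{stair}) and of the three operations below.

\smallskip
{\bf 5. (Adding a corrugation and creating a weight)} First, add $\hat v_n$ with $n=l-T$ to $v$. We check in step 7 that, before this addition:
\begin{equation}\label{orth}
\hat v_n\cdot\nabla^2v=0.
\end{equation}
Hence $\sym((\nabla v)^T\nabla\hat v_n)=\sym\nabla((\nabla v)^T\hat v_n)$ is admissible. Dropping the index $n$, we have:
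$$(\nabla\hat v)^T\nabla\hat v=h(f')^2\xi\otimes\xi+\tfrac12\sym\nabla(f^2\nabla h)+f^2\big((\nabla A)^T\nabla A-\tfrac12\nabla^2h\big).$$
The first term cancels the term $n=l-T$ of (\ref{ind1}). By (\ref{TN}) and by (\ref{hl}) below, at index $n$, we have $|\nabla^iA|\lesssim\rho_l^{1/2}r_l^{1-i}$ on $\supp f$ for $1\le i\le3$. So the other terms are admissible.

Second, define $h_l=\mu_l+[E]_l*\phi_{r_l}$. The last term is $O(\delta_l/K)$ and is supported in $\{a^2\ge\delta_l\}$. By (\ref{mu}), (\ref{slow}), (\ref{ind2}), the function $h_l^{1/2}=\zeta_l(h_l/\zeta_l^2)^{1/2}$ is smooth, and:
\begin{equation}\label{hl}
|\nabla^ih_l|\lesssim\rho_lr_l^{2-i}\quad(2\le i\le4),\qquad|\nabla^ih_l^{1/2}|\lesssim\Gamma\rho_l^{1/2}r_l^{1-i}\quad(0\le i\le3).
\end{equation}
Note that the first bound has no factor $\Gamma$. By (\ref{fn}):
$$h_l\,\xi_l\otimes\xi_l=h_l(f_l')^2\xi_l\otimes\xi_l-\sym\nabla(h_lF_l'\xi_l-F_l\nabla h_l)-F_l\nabla^2h_l,$$
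and the last two terms are admissible. Thus in (\ref{ind1}) we may replace $\mu_l$ by $h_l(f_l')^2$. The coordinate $[E]_l$ is then replaced by $[E]_l-[E]_l*\phi_{r_l}=O(\rho_lr_l^2)$.

\smallskip
{\bf 6. (Choosing the direction and flattening $v$)} Let $\sigma$ be a simplex of $H_l^l$. To each obstacle containing $\sigma$ attach a vector: $e_n(x_\sigma)$ for a recent $n$, and $e_n^{l-1}(x_\nu)$ for the obstacle $H_n^l\cap C_{n,\nu}^l$. By (\ref{count}) and since $k\ge d$, the orthogonal complement of these vectors in $\R^k$ has dimension at least $1+\dim\sigma$.

By induction on $\dim\sigma$, choose a unit vector $b_\sigma$ in that complement. We require it to be at distance at least $c>0$ from the span of the $b_{\sigma'}$ along any chain of proper faces of $\sigma$. This is possible, as there are boundedly many chains, each with at most $\dim\sigma$ elements. Put $e_l^l=\sum\chi_\sigma b_\sigma$, where $\chi_\sigma\ge0$ are cutoffs supported within $3\theta r_l$ of $K_\sigma$, whose sum is $1$ within $\theta r_l$ of $H_l^l$. The simplices involved at any point form a chain, so $|e_l^l|\gtrsim1$ on $\supp f_l$. By step 3, (\ref{stair}) and (\ref{span}):
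\begin{equation}\label{perp}
b_\sigma\cdot e_n(x)=0\quad\mbox{if $n$ is waiting, $x\in\supp f_n$ and }\dist(x,K_\sigma)<10\theta r_l.
\end{equation}

From now on consider only those $\sigma$ for which $K_\sigma$ is within $4\theta r_l$ of $\supp h_l$. Near them, (\ref{TN}), (\ref{slow}), (\ref{ind2}) and (\ref{hl}) give:
$$\nabla^2v=\sum_{n\ \mathrm{recent}}f_n''A_n\otimes\xi_n\otimes\xi_n+O(\rho_l^{1/2}).$$
Suppose $f_n''(x)\ne0$ with $n$ recent and $\dist(x,K_\sigma)<10\theta r_l$. Then $b_\sigma\perp e_n(x_\sigma)$, so $|b_\sigma\cdot e_n(x)|\lesssim r_l/r_n$ and $|f_n''\,b_\sigma\cdot A_n|\lesssim\Gamma\rho_n^{1/2}r_l/r_{n+T}\le\rho_l^{1/2}$. Let $\ell_\sigma$ be the affine Taylor polynomial of $b_\sigma\cdot v$ at $x_\sigma$, and $\psi_\sigma=\ell_\sigma-b_\sigma\cdot v$. It follows that within $10\theta r_l$ of $K_\sigma$:
\begin{equation}\label{psi}
|\nabla^i\psi_\sigma|\lesssim\rho_l^{1/2}r_l^{2-i}\qquad(i\le2).
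\end{equation}
Take a partition of unity at scale $r_l$, with supports of diameter $\theta r_l$. For each support, the $\sigma$ with $K_\sigma$ within $4\theta r_l$ of it form a chain. Their vectors $b_\sigma$ are uniformly independent, so we can solve $b_\sigma\cdot c=\psi_\sigma$ for $c$ in their span. Gluing the solutions gives $c_l=\sum\tilde\psi_\sigma b_\sigma$, where $\tilde\psi_\sigma$ satisfies (\ref{psi}) and is supported within $6\theta r_l$ of $K_\sigma$. Moreover:
\begin{equation}\label{flat}
b_\sigma\cdot\nabla^2(v+c_l)=0\quad\mbox{where }\dist(\cdot,K_\sigma)<4\theta r_l.
\end{equation}
The third operation is to add $c_l$ to $v$. The defect changes by:
$$-(\nabla c_l)^T\nabla c_l+2\sum\sym(\nabla\tilde\psi_\sigma\otimes\nabla\psi_\sigma)-2\sym\nabla\Big(\sum\tilde\psi_\sigma\nabla\ell_\sigma\Big),$$
which is admissible by Lemma \ref{lem_prod}.

\smallskip
{\bf 7. (Closing the induction)} We have obtained (\ref{ind1}) and the support condition for $l+1$. The right hand sides in the second line of (\ref{ind2}) grow by the factor $K^{\varepsilon/2}$ at each step, which absorbs all constants. Each coordinate of $E$ was reset during the last $d_*$ steps, so $|E|\lesssim K^{2d_*}\rho_{l+1}r_{l+1}^2=K^{-2}\delta_{l+1}$. Thus (\ref{ind2}) holds for $l+1$.

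It remains to prove (\ref{orth}). Let $\hat v_n(x)\ne0$. By (\ref{span}), $e_n(x)$ is a combination of vectors $b_\sigma$ from step $n$ with $\dist(x,K_\sigma)<4\theta r_n$. By (\ref{flat}), $e_n(x)\cdot\nabla^2v(x)=0$ at the end of step $n$. Two kinds of terms are added to $v$ between then and the addition of $\hat v_n$.

The first are the $\hat v_{n'}$ with $n-T<n'<n$. These indices were waiting at step $n$. By (\ref{perp}) at step $n$, we have $b_\sigma\cdot\hat v_{n'}=0$ near $x$.

The second are the $c_{l'}$ with $n<l'<n+T$. The index $n$ was waiting at step $l'$. By (\ref{perp}) at step $l'$, all vectors $b_\sigma$ occurring in $c_{l'}$ near $x$ are orthogonal to $e_n(x)$. This proves (\ref{orth}).

\smallskip
{\bf 8. (Convergence)} The increment of $v$ at step $l$ is supported in $\{a^2\ge\delta_l/4\}$. Its $i$-th derivatives are bounded by $C_Kr_l^{2-i-\varepsilon/2}$ for $i\le2$. Hence the fields $v$ converge in $\C^{1,s}$ and the fields $w$ converge uniformly. The limit graph $Z_\infty$ is within $O(a)$ of $\bar Z$.

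The defects (\ref{ind1}) tend to zero, so $2\sym\nabla w=-(\nabla v)^T\nabla v$ in the limit. Since $\Delta w=2\,\mathrm{div}\sym\nabla w-\nabla\mathrm{tr}\sym\nabla w$, Schauder estimates on unit balls give $\nabla w\in\C^{0,s}$. By interpolation, $|\nabla Z_\infty-\nabla\bar Z|\lesssim a^{s/(1+s)}\le a^{1/3}$. Take $Z'=Z_\infty\circ\varphi$ and undo the symmetries.
\end{proof}

\section{Piecewise affine solutions of bounded complexity}\label{sec_PL}

We first adapt Brehm's extension theorem \cite{Brehm} to null graphs. The additional difficulty is to avoid \emph{vertical} directions, that is nonzero vectors $(0,0,w)$.

\begin{lemma}\label{lem_ext}
Let $A\subset\mathrm{int}A^+$ be finite unions of closed cubes. Let $P$ be a PL null graph on $A^+$ with $q(P(x)-P(x'))\le0$ for all $x,x'\in A^+$. Then $P|_A$ extends to a PL null graph on any cube containing $A$.
\end{lemma}
\begin{proof}
{\bf 1. (Inserting a point)} Use the coordinates (\ref{minty}). By a \emph{surface} we mean the set $\N=\{(y,u(y))\}$ for a bounded PL map $u:\R^d\to\R^{d+k}$ with $(\nabla u)^T\nabla u=\Id$. An example is $u=(\dist(y_1,\Z),\dots,\dist(y_d,\Z),0)$. Since $u$ is $1$-Lipschitz, $q(\zeta-\zeta')\le0$ on $\N$. In case of equality, the segment $[\zeta,\zeta']$ lies in $\N$.

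Let $z=(y_0,u_0)\notin\N$. Along each ray from $y_0$, the function $|u(y)-u_0|-|y-y_0|$ is nonincreasing, first positive and eventually negative. If it vanishes on an interval, the corresponding points of $\N$ lie on one ray from $z$. Also, $q(\cdot-z)$ is affine on each simplex of $\N$. We may therefore replace $\N\cap\{q(\cdot-z)>0\}$ by the cone with vertex $z$ over $\N\cap\{q(\cdot-z)=0\}$. The result is again a surface. It contains $z$, and its new simplices lie in the null planes:
$$\Pi^z=\mathrm{aff}\big(z,\ \Pi\cap\{q(\cdot-z)=0\}\big),$$
where $\Pi$ is the plane of an old simplex. Inserting in turn all vertices of a triangulation of $P(A^+)$, we obtain a surface $\N\supset P(A^+)$.

\smallskip
{\bf 2. (Generic insertions)} Let $\mu(\Pi)$ be the dimension of the space of vectors $(0,0,w)$ parallel to $\Pi$. We claim that $\mu(\Pi^z)\le\max\{\mu(\Pi)-1,0\}$ for $z=(x_z,v_z,w_z)$ outside a proper affine subspace.

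If $\mu(\Pi)=0$, let $\bar z\in\Pi$ be the point above $x_z$, and assume that its $v$-component differs from $v_z$. Vectors parallel to $\mathrm{aff}(z,\Pi)$ with zero $x$-component are multiples of $\bar z-z$. None is vertical.

If $\mu(\Pi)>0$, the projection $X$ of $\Pi$ to the $x$-space is proper, and we assume $x_z\notin X$. Then the vertical vectors of $\Pi^z$ are vertical vectors of $\Pi$ that are $q$-orthogonal to $\zeta-z$, for $\zeta\in\Pi$. By (\ref{maximal}), the vertical vectors of $\Pi$ are all $(0,0,w)$ with $w$ normal to $X$. As $x_z\notin X$, the orthogonality is a nontrivial condition. The claim follows.

\smallskip
{\bf 3. (Separating vertical simplices from $P(A)$)} Let $\N^\circ$ be the set of points of $\N$ all of whose adjacent $d$-simplices have $\mu=0$. It contains $P(A)$, because $P(A^+)$ is a neighbourhood of $P(A)$ in $\N$.

Consider a segment in $\N$ with direction $n$, and an interior point $\zeta$ of it. From $q(\zeta'-\zeta\pm tn)\le0$ for $\zeta'\in\N$, we see that $n$ is $q$-orthogonal to all planes adjacent to $\zeta$. By (\ref{maximal}) it is parallel to them, so near $\zeta$ the surface is invariant under translations along $n$. Thus the set of adjacent planes is constant along the open segment. By induction, the convex hull of points $z_i\in\N^\circ$ with all $q(z_i-z_j)=0$ lies in $\N^\circ$.

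Let now $z_i$ be the vertices of a triangulation of $P(A)$, and let $\zeta\in\N\setminus\N^\circ$. Put $n_i=z_i-\zeta$ and $I=\{i:q(n_i)=0\}$. For $i,j\in I$ we have $q(n_i,n_j)=-\frac12q(z_i-z_j)\ge0$. If a convex combination of these $n_i$ vanished, the $z_i$ involved would satisfy $q(z_i-z_j)=0$, and we would get $\zeta\in\N^\circ$. Hence there is $e$ with $q(e,n_i)>0$ for all $i\in I$. Adding a large multiple of $\sum_In_i$ we achieve $q(e)>0$; if $I$ is empty, take any such $e$. For small $t>0$, the point $z=\zeta+te$ satisfies:
\begin{equation}\label{sep}
q(\zeta-z)>0,\qquad q(\cdot-z)<0\ \mbox{ on }P(A).
\end{equation}

\smallskip
{\bf 4. (Conclusion)} Suppose that $\mu\le\mu_1$ for all simplices over a large ball in the $y$-space, with $\mu_1\ge1$. The points over a smaller closed ball that lie in simplices with $\mu=\mu_1$ form a compact set. Cover it by finitely many sets $\{q(\cdot-z)>0\}$, with $z$ as in (\ref{sep}) and within distance $1$ of $\zeta$. Insert generic small perturbations of these points, one by one. The surface is unchanged near $P(A)$, and by step 2 we now have $\mu\le\mu_1-1$ over the smaller ball.

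In at most $d$ such rounds $\sup|u|$ grows by at most $d$, so each insertion acts only within a fixed distance of its point. Starting from a sufficiently large ball, we thus reach $\mu=0$ over any prescribed ball $B$.

On $\N$, the function $x-y/2$ is bounded. Hence $x$ maps $\N$ onto $\R^d$, and the preimage of the given cube lies over $B$ if $B$ is large. Two points of this preimage with the same $x$ satisfy $|v-v'|^2\le0$. If they were distinct, they would be joined by a vertical segment in $\N$. So the preimage is a PL null graph.
\end{proof}

Let $O\subset\R^d$ be open and bounded. A \emph{regular graph} on $O$ is a triple $(Z,a,r)$, with $r$ $1$-Lipschitz and positive on $\bar O$. We require that for each $x\in O$ the graph $Z=(id,v,w)$ is smooth on $B(x,r(x))$, and satisfies there:
\begin{equation}\label{reggraph}
\tfrac12a(x)^2\Id\le\D(Z)\le2a(x)^2\Id,\qquad|\nabla^2v|\le\frac{a(x)}{r(x)},\qquad|\nabla\D(Z)|\le\frac{a(x)^2}{r(x)}.
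\end{equation}
Let $d_O(x)$ be the distance from $x$ to $\R^d\setminus O$ in the length metric $|dx|/r$.

We use a large constant $R_1$ and then a small constant $c_0$. Consider the maximal dyadic cubes $Q$ with side $\ell_Q\le c_0\inf_Qr$, and keep those contained in $O$. They cover $\{d_O\ge1/2\}$. Cubes within $100R_1\ell_Q$ of $Q$ have sides between $\ell_Q/2$ and $2\ell_Q$.

To each $Q$ attach a symmetry, called its \emph{frame}, as follows. First rescale by $(x/\ell_Q,\,v/(a_Q\ell_Q),\,w/(a_Q^2\ell_Q))$, where $a_Q\approx a$ is a power of $2$. Then use integer matrices $B,\Omega$ and an integer translation, so that $Q$ becomes $[0,1]^d$ and $Z,\nabla Z$ become bounded at its center. Now $\nabla^2w$ is a linear combination of $\nabla\D(Z)$ and $(\nabla v)^T\nabla^2v$. So in this frame, on the ball of radius $100R_1$:
\begin{equation}\label{frame}
|\nabla Z|\lesssim1,\qquad\D(Z)\approx\Id,\qquad q(Z(x)-Z(x'))\le-c|x-x'|^2,
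\end{equation}
with constants independent of $R_1$. The last bound is Jensen's inequality along the segment. Transition maps between frames of cubes at bounded distance have bounded coefficients in $2^{-C}\Z$. Thus they belong to a finite list. By a \emph{finite list} we always mean one independent of $O,Z,a,r$.

\begin{proposition}\label{prop_PL}
There are $R_0\le R_1/10$ and a PL null graph $P$ on the union of the cubes such that, in the frame of any $Q$:
\begin{itemize}
\item[(i)] $|P-Z|\lesssim1$ on $Q$;
\item[(ii)] $q(P(x)-P(x'))<0$ for $x\in Q$ and $R_0\le|x-x'|\le10R_1$;
\item[(iii)] the cubes within distance $10R_1$ of $Q$, their frames, and the restriction of $P$ to them, belong to a finite list.
\end{itemize}
\end{proposition}
\begin{proof}
Write $\lambda Q$ for concentric dilates, and fix a small $\kappa$. On $2\kappa Q$ define the \emph{patch} of $Q$. In the frame of $Q$ it is the null graph $x\mapsto(x,v_Q,w_Q)$, where $(v_Q,w_Q)\in\kappa\Z^{k+d}$ is nearest to the value of $(v,w)$ at the center. Patches are $O(\kappa)$-close to $Z$. By (\ref{frame}), differences of points in distinct patches within distance $50R_1$ have $q<0$.

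Call $Q,Q'$ \emph{neighbours} if $\dist(Q,Q')\le R_1\max\{\ell_Q,\ell_{Q'}\}$. Colour the cubes with boundedly many colours $i=1,2,\dots$, so that distinct neighbours have distinct colours. Put $\lambda_i=1+2^{-i}$. For $Q$ of colour $i$, we construct a PL null graph $P_Q$ on a large cube, with two properties. It agrees with the patch of every neighbour $Q'$ on $\lambda_i\kappa Q'$. It agrees with $P_{Q'}$ on $\lambda_iQ'$ for every neighbour $Q'$ of smaller colour.

Any such $P_Q$ satisfies $|P_Q-Z|\le C_0$ on $2Q$, with $C_0$ independent of $R_1$. Indeed, write $P_Q(x)-Z(x)=(0,v',w')$. Testing $q\le0$ against a point of a patch above $x'$, at bounded distance, gives:
$$|v'|^2+2w'\cdot(x-x')\le C(1+|v'|),$$
and we may choose $x'$ with $w'\cdot(x-x')\ge|w'|$. By (\ref{frame}) there is thus $R_0$, independent of $R_1$, such that points of these pieces or patches at distance between $R_0$ and $50R_1$ have $q<0$. We now fix $R_1=10(R_0+d)$.

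To construct $P_Q$, consider the required data, with $\lambda_{i-1}$ in place of $\lambda_i$. Two of their points at distance at least $R_0$ have $q<0$. Two points at smaller distance come from neighbouring cubes. They either both lie in patches, or both lie on the graph $P_{Q'}$ of the latest cube involved. In all cases $q\le0$, and the data agree on overlaps. So Lemma \ref{lem_ext} yields $P_Q$.

By induction on $i$, the data in the frame of $Q$ belong to a finite list, and we fix one extension for each item. Finally put $P=P_Q$ on $Q$.
\end{proof}

\section{Rounding off the faces and a proof of Theorem \ref{th_stage}}\label{sec_stage}

In this section $d>k$, and we assume Proposition \ref{completion} for all $j<d$. Given $s<\bar s_d$, fix $s_d\in(s,\bar s_d)$ and $m\ge4$ with:
\begin{equation}\label{mchoice}
(m-2)\gamma\ge2d,\qquad\mbox{where now }\ \gamma=p(1-s/s_d).
\end{equation}
Put $\mu_d=m$, $m_d=m-1$, $s_{d-1}=s_d$ and $m_{d-1}=m+1$. For $j=d-1,\dots,1$ apply Proposition \ref{completion} to $s_j$, and let $s_{j-1}$ be the resulting $s'$. Choose $\mu_j\ge6m_j$ admissible there, and put $m_{j-1}=\mu_j+1$.

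Let $P$ be a PL null graph, and $x$ an interior point of its domain. Let $P_x$ be the conical extension to $\R^d$ of the germ of $P$ at $x$. Let $L_x$ be the space of directions $e$ for which $\partial_eP_x$ is constant. The \emph{face} $F$ of $x$ is the connected component of $x$ in $\{x'\in x+L_x:P_{x'}=P_x\}$. It is open in $x+L_x$, and it is a union of open simplices of any triangulation adapted to $P$. We write $P_F,L_F$ for $P_x,L_x$.

For $y\in\R^d$, let $F[y]$ be the face containing $x+t(y-x)$ for small $t>0$. By connectedness, it does not depend on $x\in F$. If $y\notin x+L_F$, then $L_{F[y]}$ contains $L_F$ and $y-x$, so $F[y]$ has smaller codimension than $F$. For $y'$ near $y$ we have $P_F(y')=P_{F[y]}(y')$ and $F[y']=(F[y])[y']$.

The \emph{model} of a face $F$ of codimension $0$ is $Z_F=P_F$. If $F$ has codimension $j\ge1$, and models of the faces $F[y]\ne F$ are given, a \emph{model} of $F$ is a sheet $Z_F$ on $\R^d$ with the following properties, for $x\in F$.
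\begin{itemize}
\item[(M1)] $Z_F-P_F$ is bounded and invariant under translations along $L_F$. Its first component is normal to $L_F$, and it is $q$-orthogonal to $\partial_eP_F$ for $e\in L_F$.
\item[(M2)] $\nabla Z_F\in G^{s_j,p_j}$. If $j<d$ then $Z_F$ is null. If $j=d$ then $\D(Z_F)\approx\langle\cdot-x\rangle^{-m}\Id$.
\item[(M3)] Each $y\notin x+L_F$ has a neighbourhood $V$ such that $Z_F-Z_{F[y]}$ and its gradient are $O(R^{-m_j})$ on $x+R(V-x)$, as $R\to\infty$.
\end{itemize}

\begin{lemma}\label{lem_model}
Given models of all faces $F[y]\ne F$, there exists a model of $F$.
\end{lemma}
\begin{proof}
{\bf 1. (Reduction to a pointed cone)} After a symmetry, $x=0$, $P_F(0)=0$, $L_F=\{0\}\times\R^{d-j}$, and $\partial_eP_F=(e,0,0)$ for $e\in L_F$. By (M1), the cone $P_F$ and the given models are then products with $L_F$ of maps on $\R^j$. We work with these maps, and write $P$ for the cone. It is $1$-homogeneous and has no constant directional derivative.

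We have $q(P(y),P(y'))=-\frac12q(P(y)-P(y'))\ge0$. Suppose that a convex combination of points $P(y_i)$, with $|y_i|=1$ and positive weights, vanishes. Then $P(y_1)$ is $q$-orthogonal to all planes of the cone, so by (\ref{maximal}) it lies in all of them. This makes $\partial_{y_1}P$ constant, a contradiction. Hence there is a basis $\{\ell_i\}$ of linear forms on $\R^{2j+k}$ with:
\begin{equation}\label{pointed}
\ell_i(P(y))\ge|y|\quad\mbox{for all }i,y.
\end{equation}

{\bf 2. (Gluing)} Cover the unit sphere by finitely many small neighbourhoods of points $y$, and take a subordinate $0$-homogeneous partition of unity $\chi_y$. Put $Z^\infty=\sum\chi_yZ_{F[y]}$. Near the ray through any $y'\in\supp\chi_y$, property (M3) for $F[y]$ shows that $Z_{F[y]}$ is asymptotic to $Z_{F[y']}$. By compactness, the models involved at a point at distance $R$ from $0$ agree to first order up to $O(R^{-m_{j-1}})$. Thus, outside a large ball, $Z^\infty-P$ is bounded, $\D(Z^\infty)=O(|y|^{-m_{j-1}})$, and $Z^\infty$ satisfies (M3).

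The graph $Z^0=P*\phi_1$ is at bounded distance from $P$, and $\D(Z^0)\ge0$ by Jensen's inequality. For large $R$, a cutoff gives a map $\varphi$ with $\sup|\nabla\varphi-\Id|<1/4$, equal to $id$ on $B(0,R/2)$ and to the first component of $Z^\infty$ outside $B(0,R)$. Let $t$ pass from $0$ to $1$ in $\{R\le|y|\le2R\}$, with $|\nabla t|\lesssim1/R$. Put $Z^1=(1-t)Z^0\circ\varphi+tZ^\infty$. Then $\nabla Z^1$ and $Z^1-P$ are bounded uniformly in $R$. By (\ref{convex}), $\D(Z^1)\ge-(C/R)\Id$ on $B(0,2R)$.

\smallskip
{\bf 3. (Creating a positive defect)} Let $\mu=\mu_j$ and $\Phi=-\sum_i(1+\ell_i)^{2-\mu}$. Denoting by $\nabla^q$ the gradient with respect to $q$, put:
$$Z^2=Z^1+\kappa R\,(\nabla^q\Phi)(Z^1/R).$$
By (\ref{pointed}), $1+\ell_i(Z^1/R)\approx\omega:=1+|y|/R$. A direct computation gives:
$$\D(Z^2)=\D(Z^1)+2\kappa(\mu-1)(\mu-2)\sum_i\frac{\nabla\ell_i(Z^1)\otimes\nabla\ell_i(Z^1)}{(1+\ell_i(Z^1/R))^{\mu}}+O(\kappa^2\omega^{-2\mu}).$$
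The sum is $\approx\omega^{-\mu}\Id$, because $\{\ell_i\}$ is a basis. Choose first $\kappa$ small and then $R$ large. As $m_{j-1}>\mu$, the map $Z^2$ is a sheet with $\D(Z^2)\approx\langle y\rangle^{-\mu}\Id$ and $\nabla Z^2\in G^{s_{j-1},p_j}$. It agrees with $Z^1$ to first order up to $O(\langle y\rangle^{1-\mu})$. If $j=d$ take $Z_F=Z^2$. If $j<d$, apply Proposition \ref{completion} to $Z^2$.
\end{proof}

For a $\C^1$ graph $(id,v,w)$ we define good balls and $r_\Lambda$ as in section \ref{sec_prep}, using its defect and the oscillation of $\nabla v$.

\begin{proposition}\label{prop_model}
There are $\Lambda,C_1$ such that for every $\theta>0$ there are $W,C_\theta$ with the following property. For any regular graph $(Z,a,r)$ on $O$ there is a $\C^1$ graph $\tilde Z$, equal to $Z$ outside $\{d_O>2\}$, for which $b=|\D(\tilde Z)|^{1/2}$ and $\varrho=\min\{r_\Lambda,r\}$ satisfy on $O$:
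\begin{align}
&|\nabla(\tilde v-v)|+\frac{|\tilde v-v|}r\le C_1a,\qquad|\nabla(\tilde w-w)|+\frac{|\tilde w-w|}r\le C_1a(a+|\nabla v|),\label{m1}\\
&a/C_\theta\le b\le C_1a,\qquad\varrho\ge r/C_\theta,\label{m2}\\
&\int_Ob^p\varrho^{-sp}\le\theta\int_Oa^pr^{-sp}+C_1\int_{O\cap\{d_O<W\}}a^pr^{-sp}.\label{m3}
\end{align}
\end{proposition}
\begin{proof}
All estimates on a cube are written in its frame. Implicit constants do not depend on $\theta$.

\smallskip
{\bf 1. (Scales)} Let $\nu,\epsilon_0$ be small constants, and let $t_0$ be small depending on $\theta$. Smoothing a function of $d_O$, we find $W$ and a smooth $t:O\to[t_0,1]$ with:
$$t=1\mbox{ on }\{d_O\le2\},\qquad t=t_0\mbox{ on }\{d_O\ge W-1\},\qquad|\nabla\log t|+|\nabla^2\log t|\le\nu.$$
Put $\epsilon=\min\{\epsilon_0,t^{1/(m-2)}\}$. Take $P$ from Proposition \ref{prop_PL}. Since $q$ vanishes on differences of points of $P(F)$, faces meeting $\{d_O\ge1\}$ have diameter at most $2R_0$, by (ii). To each of them, and to the faces $F[y]$ around them, assign a cube meeting the face and a power of two $\epsilon_F$ within a factor $2$ of $\epsilon$ on that cube. If $\nu R_1$ is small, the ratios $\epsilon_{F[y]}/\epsilon_F$ take finitely many values.

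We now choose the models, by induction on codimension. Dilate the whole space by $1/\epsilon_F$ about a point of $P(F)$. The cone $P_F$ and the dilated models of the faces $F[y]$ then belong to a finite list, by (iii) and the inductive hypothesis. Apply Lemma \ref{lem_model} once for each item, and dilate back. So each $Z_F$ is the $\epsilon_F$-dilate of a member of a finite list.

\smallskip
{\bf 2. (Gluing)} Cover each cube by finitely many balls $V_x$ centered at points $x$, with $P=P_x$ on $2V_x$. We choose them, and a subordinate partition of unity $\chi_x$, from a finite list. Let $F(x)$ be the face of $x$, and consider $\sum\chi_xZ_{F(x)}$.

By (M3) and compactness, the models involved at a given point agree to first order up to $O(\epsilon^{m-1})$. Near a vertex, that is a face $\{x_F\}$ of codimension $d$, only its own model is involved. The first component of the sum is $O(\epsilon)$-close to $id$, with gradient within $1/3$ of $\Id$. So on $\{d_O\ge3/2\}$ the sum parametrizes a graph $Z^*$, with $|Z^*-Z|+|\nabla Z^*|\lesssim1$. Define:
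$$\tilde Z=(1-t)Z^*+tZ.$$
Undoing the frame gives (\ref{m1}). The error term in (\ref{convex}) is $O(\nu t)$, and the gluing error is $O(\epsilon^{m-1})=O(\epsilon_0t)$. For small $\nu,\epsilon_0$ both are absorbed by $t\D(Z)$. Thus, summing over the boundedly many nearby vertices:
\begin{equation}\label{b}
\D(\tilde Z)\approx b^2\Id,\qquad b^2\approx t+\sum_F\big\langle(x-x_F)/\epsilon\big\rangle^{-m}.
\end{equation}
As $t\ge t_0$, and gradients of the finitely many models are uniformly continuous on bounded sets, (\ref{m2}) follows.

\smallskip
{\bf 3. (The integral bound)} By (M2), there is a function $G\ge1$, with bounded $L^p$ averages on balls of radius $\epsilon$, such that:
$$\osc_{B(x,\varrho')}\nabla\tilde v\lesssim G(x)(\varrho'/\epsilon)^{s_d}\qquad\mbox{for }\varrho'\le\epsilon.$$
By (\ref{b}), $b$ is comparable to a constant on such balls. Hence $\varrho\gtrsim\epsilon(b/G)^{1/s_d}$, for a $\Lambda$ independent of $\theta$. By (\ref{mchoice}) and (\ref{b}):
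$$\int_Qb^p\varrho^{-sp}\lesssim\epsilon^{-sp}\int_Qb^\gamma G^p\lesssim\epsilon^{-sp}\big(t^{\gamma/2}+\epsilon^d\big)\lesssim\epsilon^{d-sp}.$$
In the last step we used $t\lesssim\epsilon^{m-2}$, as $\epsilon_0$ is now fixed. In the same frame $\int_Qa^pr^{-sp}\approx1$. Since $sp<k+1\le d$, the ratio of the two integrals is bounded for every cube. It is at most $\theta$ for the cubes meeting $\{d_O\ge W\}$, if $t_0$ is small. On $\{d_O\le7/4\}$ we simply have $b\approx a$ and $\varrho\approx r$. This proves (\ref{m3}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{th_stage}.}

{\bf 1. (Localization)} Fix $\theta>0$, to be chosen later, and let $W$ be as in Proposition \ref{prop_model}. Let $W'$ be a large dimensional multiple of $W$. Denote by $B^*(x)$ the ball of radius $W'$ about $x$ in the metric $g/r^2$. On it $\log r$ differs from $\log r(x)$ by at most $W'$, and its diameter is at most $2W'e^{W'}r(x)$.

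For large $R$, choose $t\in[0,R)$ at random and consider the bands $\{t+(i-1)R<\log r<t+iR\}$, $i\in\Z$. Cut the $i$-th band by a randomly translated grid of open cubes, with side $Re^{t+iR}$, in the ambient Euclidean space. Call the connected components of the pieces \emph{clusters}. The probability that $B^*(x)$ is not contained in one cluster is $O(W'e^{W'}/R)$. So for large $R=R(\theta)$ there is a choice for which the set $U_0$ of such $x$ satisfies:
\begin{equation}\label{bad}
\int_{U_0}a^pr^{-sp}\le\theta\int_Ua^pr^{-sp}.
\end{equation}

{\bf 2. (Passing to the model and back)} Let $O$ be a cluster and $x_0\in O$. Below, $C_R$ denotes constants depending on $R$, and $\tau$ is small in terms of $R$. The cluster is connected and is covered by $C_R$ balls $B(x,r(x)/2)$ with $x\in O$. So $a$ and $r$ vary on it by at most the factor $C_R$.

Use normal coordinates $y$ at $x_0$. After a rigid motion, $u(x_0)=0$ and $\nabla u(x_0)=(\Id,0)+O(a^2)$. On the balls $B(x,r(x))$ with $x\in O$ we then have:
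$$|\nabla u-(\Id,0)|\le C_Ra,\quad|u-(y,0)|\le C_Rar,\quad|g-\Id|+r|\nabla g|\le C_Rr^2\le C_R\tau^2a^2.$$
Through (\ref{minty}), the pair $(y,u(y))$ defines a graph $Z$. The change of variable $y\mapsto x$ has gradient close to $\Id$, and moves points by much less than $r$. By (\ref{regular}), $(Z,a,cr)$ is a regular graph on the image of $O$, with a dimensional constant $c$. From the formula for $\nabla^2w$ used in (\ref{frame}), we also get $|\nabla w|\le C_Ra^2$.

Apply Proposition \ref{prop_model}. By (\ref{m1}), $|\nabla\tilde w|\le C_Ra^2$ and $|\tilde w-w|\le C_Ra^2r$. Thus (\ref{minty}) turns $\tilde Z$ into a $\C^1$ map $u'(y)$. It equals $u$ within a fixed $g/r^2$-distance of $\partial O$, and $|u'-u|+|\nabla u'-\nabla u|\lesssim a$. Its defect equals $\D(\tilde Z)$, up to the change of variable and an error $C_R\tau^2a^2$. On balls of radius at most $r$:
$$\osc\nabla u'\lesssim\osc\nabla\tilde v+C_R(a^2+r).$$
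For small $\tau$ these errors are negligible compared with the lower bound on $b$ in (\ref{m2}).

Do this in every cluster. We get $u'\in\C^1(U)$ and constants $\Lambda',C_2$ independent of $\theta$, such that $b=|\D(u')|^{1/2}$ satisfies:
$$c_\theta a\le b\le C_2a,\qquad r_{\Lambda'}\ge c_\theta r,\qquad\int_Ub^pr_{\Lambda'}^{-sp}\le C_2\theta\int_Ua^pr^{-sp}.$$
The last bound follows from (\ref{m3}) and (\ref{bad}), as $U_0$ contains all the sets $\{d_O<W\}$ and all points outside the clusters.

\smallskip
{\bf 3. (Restoring regularity)} Apply Lemma \ref{lem_NK} to $u'$, with $\Lambda'$ and $\kappa=1/(2C_2)$. This gives (\ref{st1}), and:
$$\int_U\tilde a^p\tilde r^{-sp}\le C_3\int_Ub^pr_{\Lambda'}^{-sp}+C_3\tau^{-sp}\int_Ub^{p-sp},$$
with $C_3$ independent of $\theta$. The choice $\theta=1/(2C_2C_3)$ yields (\ref{st2}).\hfill$\Box$

\section{The iteration and a proof of Theorem \ref{th_final}}\label{sec_NK}

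Assume Theorem \ref{th_stage} in dimension $d>k$.

\begin{proposition}\label{prop_iter}
Given $\Lambda$ and $s<\bar s_d$, there are $\tau_1,C,\beta>0$ with the following property. Let $u\in\C^1(U)$ satisfy $r_\Lambda>0$, $b=|\D(u)|^{1/2}\le\tau_1$ and:
\begin{equation}\label{finite}
\int_Ub^p\min\{r_\Lambda,b\}^{-sp}<\infty.
\end{equation}
Then there are an isometric immersion $\bar u\in\C^{1,\beta}_{loc}(U)$, a continuous $r_0>0$, and $G\in L^p(U)$ with $G\ge br_0^{-s}$, such that:
$$|\bar u-u|+|\nabla\bar u-\nabla u|\le Cb,\qquad\osc_{B(x,\varrho)}\nabla\bar u\le G(x)\varrho^s\quad\mbox{for }\varrho\le r_0(x).$$
\end{proposition}
\begin{proof}
Lemma \ref{lem_NK} gives a regular subsolution $(u_0,a_0,r_0)$ to which Theorem \ref{th_stage} applies. Iterating, we obtain $(u_n,a_n,r_n)$ with $a_{n+1}\le a_n/2$ and $r_{n+1}\ge cr_n$. So $u_n$ converges in $\C^1$ to an isometric immersion $\bar u$, with $|\nabla\bar u-\nabla u_n|\lesssim a_n$. By (\ref{st2}) and (\ref{finite}), $\sum_n\int_Ua_n^pr_n^{-sp}<\infty$. Hence $G=C\sup_na_nr_n^{-s}$ belongs to $L^p$.

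Given $\varrho\le r_0(x)$, take the first $n$ with $r_{n+1}(x)<\varrho$. Then $cr_n(x)<\varrho\le r_n(x)$, and by (\ref{regular}) the oscillation of $\nabla\bar u$ on $B(x,\varrho)$ is $O(a_n(x))$. This is at most $G(x)\varrho^s$. Since $a_n\le2^{-n}$ and $\varrho>c^{n+1}r_0(x)$, it is also $O((\varrho/r_0(x))^\beta)$, where $c^\beta=1/2$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{completion} for $j=d$.} Take any $s'\in(s,\bar s_d)$. As in step 1 of section \ref{sec_low}, a symmetry and (\ref{minty}) turn $Z$ into a map $u$ on $\R^d$. It has $\nabla u\in G^{s',p}$ and $b\approx\lambda\langle y\rangle^{-\mu/2}$, with $\lambda$ as small as we wish. Let $G'=1+G_{\nabla u}/\lambda$, computed with the exponent $s'$. For some $\Lambda$ independent of $\lambda$ we have $r_\Lambda\gtrsim(b/(\lambda G'))^{1/s'}$. So for fixed $\lambda$ the integrand in (\ref{finite}) is bounded by a multiple of $b^{p-sp}+b^{p(1-s/s')}(G')^p$, which is integrable for large $\mu$.

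Apply Proposition \ref{prop_iter}. For $r_0(x)<\varrho\le1$, the oscillation of $\nabla\bar u$ on $B(x,\varrho)$ exceeds that of $\nabla u$ by at most $Cb(x)\le CG(x)\varrho^s$. Thus $\nabla\bar u\in G^{s,p}$. Replace $u$ by $\bar u$ in (\ref{minty}), keeping the parametrization of $y$, and undo the symmetry. For small $\lambda$ the result is a null sheet, which agrees with $Z$ to first order up to $O(\langle x\rangle^{-\mu/2})$.\hfill$\Box$

\medskip
This closes the induction: Theorem \ref{th_stage} and Proposition \ref{prop_iter} hold for all $d>k$.

\medskip
\noindent{\bf Proof of Theorem \ref{th_final}.} Let $u$ be a $\C^1$ isometric immersion and let $\delta>0$ be small. Take a smooth $u_\delta$, within $\delta$ of $(1-\delta)u$ in $\C^1$, with $\delta g\le\D(u_\delta)\le3\delta g$. If $M$ is closed, put $U=M$. Then $r_{10}$ is bounded below, and (\ref{finite}) holds.

If $M$ has a boundary, regard it as a domain in its double. Extend $g$ and $u_\delta$, with the same inequalities, to a neighbourhood of the closure of a smooth open set $U\supset M$. Replace $g$ by $(\nabla u_\delta)^T\nabla u_\delta+\zeta\D(u_\delta)$, and extend this metric to the double. Here $\zeta\le1$ is smooth, equals $1$ on $M$, and $\zeta\approx\dist(\cdot,\partial U)^2$ on $U$. Then both $b$ and $r_{10}$ are comparable to $\dist(\cdot,\partial U)$, so (\ref{finite}) holds again.

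In both cases, Proposition \ref{prop_iter} gives an isometric immersion $\bar u\in\C^{1,\beta}(M)$ within $C\delta^{1/2}$ of $u$ in $\C^1$. For nearby points of $M$ it satisfies $|\nabla\bar u(x)-\nabla\bar u(y)|\le G(x)\dist(x,y)^s$, with $G\in L^p$. Hence $\bar u\in W^{1+s'',p}$ for all $s''<s$. As the range (\ref{range}) is open in $s$, the first assertion follows. The second follows from the Nash-Kuiper theorem and the $\C^1$-openness of embeddings.\hfill$\Box$

\section{The endpoint and a proof of Theorem \ref{th_rigid}}\label{sec_rigid}

We follow the argument of Tompkins \cite{Tompkins}, with the algebraic step due to Otsuki and Springer \cite{Otsuki}. The maximum principle is replaced by its $W^{2,k+1}$ version.

Fix a chart containing the ball $B(0,2R)$, in which $g\ge\Id$. Suppose that $u\in W^{2,k+1}$ is isometric and $|u|\le\delta$. Almost everywhere $\partial_{ij}u=\Gamma_{ij}^l\partial_lu+\mathrm{II}_{ij}$, where $\mathrm{II}$ takes values in the $k$-dimensional normal space. The identity:
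$$\partial_{ij}u\cdot\partial_{lm}u-\partial_{il}u\cdot\partial_{jm}u=\partial_j(\partial_iu\cdot\partial_{lm}u)-\partial_l(\partial_iu\cdot\partial_{jm}u)$$
holds for $W^{2,2}$ maps. Therefore the Gauss equation holds almost everywhere.

By Fubini's theorem there is a $(k+1)$-dimensional coordinate disc $B$, of radius $R$ and center $x_0$, on which $u\in W^{2,k+1}$ and these facts hold almost everywhere. Let $h=|u|^2-\frac12|x-x_0|^2$ on $B$. If $\delta<R/2$, then $h(x_0)>\max_{\partial B}h$. The Alexandrov estimate \cite[section 9.1]{GT} says that a $W^{2,n}$ function on an $n$-dimensional ball, which exceeds its boundary maximum, has nonpositive Hessian on a set of positive measure. At a typical point of this set, $u\cdot\nabla^2u(X,X)\le-\frac12|X|^2$ for all $X$ tangent to $B$. For small $\delta$ this gives:
$$|\mathrm{II}(X,X)|\ge|X|^2/(4\delta).$$
The $k$ homogeneous quadratic equations $\mathrm{II}(z,z)=0$ have a nonzero solution $z=X+iY\in\mathbb{C}^{k+1}$. Thus $\mathrm{II}(X,X)=\mathrm{II}(Y,Y)$ and $\mathrm{II}(X,Y)=0$. Normalize so that $\max\{|X|,|Y|\}=1$. The Gauss equation yields:
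$$\mathrm{Riem}_g(X,Y,Y,X)=|\mathrm{II}(X,X)|^2\ge1/(16\delta^2).$$
Since the curvature of $g$ is bounded, $\delta$ is bounded below.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Brehm} U. Brehm, \emph{Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$}, J. Geom. 16 (1981).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{A Nash-Kuiper theorem for isometric immersions beyond Borisov's exponent}, preprint (2025).

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen and M. Lewicka, \emph{Full flexibility of the Monge-Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem{CK} S.-S. Chern and N. Kuiper, \emph{Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space}, Ann. of Math. 56 (1952).

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symposia 7 (2012).

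\bibitem{CM} S. Conti and F. Maggi, \emph{Confining thin elastic sheets and folding paper}, Arch. Ration. Mech. Anal. 187 (2008).

\bibitem{DP} C. De Lellis and M. R. Pakzad, \emph{The geometry of $C^{1,\alpha}$ flat isometric immersions}, arXiv:2001.11000.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer (2001).

\bibitem{Gromov} M. Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017).

\bibitem{Inauen} D. Inauen, \emph{Flexibility of codimension one $C^{1,\theta}$ isometric immersions}, arXiv:2603.08382.

\bibitem{IL} D. Inauen and M. Lewicka, \emph{Flexibility for the Monge-Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{JP} R. Jerrard and M. R. Pakzad, \emph{Sobolev spaces of isometric immersions of arbitrary dimension and codimension}, arXiv:1405.4765.

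\bibitem{Kuiper} N. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).

\bibitem{LN} J. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005).

\bibitem{Lew} M. Lewicka, \emph{The Monge-Amp\`ere system: convex integration in arbitrary dimension and codimension}, arXiv:2210.04363.

\bibitem{LL} M. Lewicka and H. Li, \emph{Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

\bibitem{LPS} S. Li, M. R. Pakzad and A. Schikorra, \emph{Fractional Sobolev isometric immersions of planar domains}, arXiv:2103.01723.

\bibitem{Minty} G. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962).

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{Nash2} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956).

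\bibitem{Ostrand} P. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965).

\bibitem{Otsuki} T. Otsuki, \emph{On the existence of solutions of a system of quadratic equations and its geometrical application}, Proc. Japan Acad. 29 (1953).

\bibitem{Pakzad} M. R. Pakzad, \emph{On the Sobolev space of isometric immersions}, J. Differential Geom. 66 (2004).

\bibitem{RZZ} A. R\"uland, C. Zillinger and B. Zwicknagl, \emph{Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\mathrm{int}(K^{lc})$}, SIAM J. Math. Anal. 50 (2018).

\bibitem{Tompkins} C. Tompkins, \emph{Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. 5 (1939).

\bibitem{WY} S. Wenger and R. Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\end{thebibliography}
\end{document}
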